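\documentclass[12pt]{article}

\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\title{On the Asymptotic Number of Relations and Higher Cells of Arithmetic Lattices in $SL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\St}{St}

\begin{document}

\maketitle

\begin{abstract}
Lubotzky and Slutsky \cite{ls22} proved that a non-uniform lattice of co-volume $v$ in a high rank simple Lie group needs only $O(\log v)$ generators. We show that, for $SL_n$ over the ring of integers of a number field, the same phenomenon holds for relations and for higher cells. If $n\ge 4j+1$, every subgroup of index $v$ has a classifying space with $O((\log v/\log\log v)^j)$ cells of dimension $j$, and this is optimal for every such $j$. For principal congruence subgroups of prime power level the number of these cells is bounded. In particular, for $n\geq 9$ they all have presentations with a bounded number of generators and relations.
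\end{abstract}

\section{Introduction}

Let $k$ be a number field of degree $d$, let $\cO$ be its ring of integers, and let $\Delta=SL_n(\cO)$ with $n\ge 3$. This is a non-uniform lattice in the high rank Lie group $SL_n(k\otimes\R)$, and the co-volume of a subgroup $\Gamma\le\Delta$ is proportional to its index $v$. Covering space theory provides $\Gamma$ with $O(v)$ generators, $O(v)$ relations and, more generally, a classifying space with $O(v)$ cells in each dimension.

For generators this is far from the truth. Abert, Gelander and Nikolov \cite{agn17} conjectured that their number is sub-linear in the co-volume for all high rank lattices. For non-uniform lattices Lubotzky and Slutsky \cite{ls22} obtained the bound $O(\log v)$, and in most simple Lie groups the optimal bound $O(\log v/\log\log v)$. The conjecture itself was later settled by Fr\k{a}czyk, Mellick and Wilkens \cite{fmw} and by Slutsky \cite{sl26}.

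Much less is known one dimension higher. The best bounds known to us, for relations and for cells, come from the rebuilding method of Abert, Bergeron, Fr\k{a}czyk and Gaboriau \cite{abfg}. In low dimensions it gives $o(v)$ cells along Farber sequences in non-uniform lattices, and saves a power of $v$ for principal congruence subgroups. Our goal is to determine the true order of growth, for subgroups of $\Delta$, in a linear range of dimensions.

We put $\lambda(v)=\log v/\log\log v$ for $v\ge16$, and $\lambda(v)=1$ otherwise. We write $\omega(q)$ for the number of primes dividing $q$. Logarithms are in base $2$, and implied constants may depend on $n$ and $\cO$.

\begin{thm}\label{main}
Let $j\geq1$ and $n\ge 4j+1$. There is a constant $C_1=C_1(n,\cO)$ such that the following hold for every subgroup $\Gamma$ of finite index $v$ in $SL_n(\cO)$.
\begin{itemize}
\item[(a)] $\Gamma$ has a classifying space with at most $C_1\lambda(v)^i$ cells of dimension $i$, for all $i\le j$.
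\item[(b)] If $n\ge9$, then $\Gamma$ has a presentation with at most $C_1\lambda(v)$ generators and at most $C_1\lambda(v)^2$ relations.
\end{itemize}
\end{thm}

Part (b) is the case $j=2$ of part (a). It also follows that
$$\dim H_j(\Gamma,M)\le C_1\lambda(v)^j\dim M$$
for every finite dimensional representation $M$ of $\Gamma$ over any field. For the principal congruence subgroups $SL_n(\cO,q)=\ker(SL_n(\cO)\to SL_n(\cO/q\cO))$ we prove more.

\begin{thm}\label{principal}
Let $j\geq 1$ and $n\ge4j+1$. There is a constant $C_2=C_2(n,\cO)$ such that for every integer $q\ge2$ the group $SL_n(\cO,q)$ has a classifying space with one vertex and at most $C_2\,\omega(q)^{i-1}$ cells of dimension $i$, for $1\le i\le j$.
\end{thm}

For example, the groups $SL_9(\Z,p^e)$ have presentations in which the numbers of generators and of relations are independent of both $p$ and $e$. Our last result says that Theorem \ref{main} cannot be improved in any of these dimensions.

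\begin{thm}\label{lower}
Let $j\geq 1$ and $n\ge4j+1$. There are $C_3>0$ and subgroups $\Gamma\le SL_n(\cO)$ of arbitrarily large finite index $v$ with
$$\dim H^j(\Gamma,\F_2)\ge C_3\lambda(v)^j .$$
\end{thm}

The homology of congruence subgroups with constant coefficients has been studied in a stable range by Charney \cite{ch84}, Putman \cite{pu15}, Calegari and Emerton \cite{ce16} and Calegari \cite{ca15}, among others. Such results do not bound the number of cells. To do that one has to control all coefficient modules at once, including the infinite dimensional ones.

Here is an outline of the proof. The starting point of \cite{ls22} is the theorem of Sharma and Venkataramana \cite{sv05}, by which a few elements generate a subgroup of finite index. We replace it by a statement about spaces. Inside the classifying space of a congruence subgroup of level $q$, consider the union $X(q)$ of the classifying spaces of its $n!$ unitriangular subgroups. It needs only a bounded number of cells, since these groups are nilpotent. Its failure to be the whole classifying space is measured by a covering $V(q)$ of $X(q)$, the Volodin space. We show that the homology of $V(q)$ becomes very small, \emph{as an abelian group}, once the level is allowed to change from $q^c$ to $q$ for a fixed $c$. This makes it possible to correct $X(q)$ with few cells. The change of level costs little, because the corresponding finite quotient is polycyclic of bounded length.

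Several ingredients have a history. The spaces $V$ are due to Volodin \cite{vo71}, and our stability argument for them is modelled on that of Suslin \cite{su82} for unital rings. The complex $\cN$ below is a variant of those of van der Kallen \cite{vdk80} and Charney \cite{ch84}. The principle that an ideal behaves like a unital ring once one passes to its powers goes back to the work on excision of Suslin and Wodzicki \cite{sw92} and of Geisser and Hesselholt \cite{gh06}. Combining triviality of an action with the Hochschild--Serre spectral sequence is a strategy of \cite{ce16,ca15}. We need these ideas in forms which are uniform in the level, and we prove those forms here.

\section{Congruence Subgroups and Their Finite Quotients}\label{sec:cong}

Let $\eps_1,\dots,\eps_n$ be the standard basis of $\cO^n$, and let $e_{ab}(t)$ denote the elementary matrices. For $J\subseteq\{1,\dots,n\}$ with $|J|\ge3$, we regard $SL_J$ as a block of $SL_n$. Let $E_J(q)$ be the group generated by the $e_{ab}(t)$ with $a,b\in J$ and $t\in q\cO$, and let $G_J(q)$ be its normal closure in $SL_J(\cO)$. We omit $J$ when it is the whole index set. We use three classical facts.

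\begin{itemize}
\item[(F1)] The group $SL_J(\cO)$ is generated by elementary matrices. The quotient $SL_J(\cO,q)/G_J(q)$ is cyclic of bounded order and central in $SL_J(\cO)/G_J(q)$. It does not change when $J$ is enlarged, so that $G(q)\cap SL_J=G_J(q)$ \cite{bms}.
\item[(F2)] $G_J(q^2)\subseteq E_J(q)$ \cite{ti76}.
\item[(F3)] $G_J(q)$ is transitive on the unimodular vectors of $\cO^J$ which are congruent to $\eps_i$ modulo $q$, for each $i\in J$ \cite[Ch.~V, \S3]{bass}.
\end{itemize}

We also need two standard ways of counting cells.

\begin{lem}\label{cells}
\begin{itemize}
\item[(a)] Let $H\trianglelefteq\Gamma$. If $H$ and $\Gamma/H$ have classifying spaces with $a_i$ and $b_i$ cells of dimension $i$, then $\Gamma$ has one with $\sum_i a_ib_{t-i}$ cells of dimension $t$.
\item[(b)] Suppose that $\Gamma$ has a presentation with $c_1$ generators and $c_2$ relations, and that $\Z$ has a free resolution over $\Z\Gamma$ of rank $s_i$ in degree $i$. Then $\Gamma$ has a classifying space with $c_t$ cells of dimension $t$, where $c_0=1$ and $c_t\le s_t+\sum_{i<t}(s_i+c_i)$ for $t\ge3$.
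\end{itemize}
\end{lem}

\begin{proof}
For (a) see \cite[\S7.1]{geo}. For (b), start from the presentation complex. Once the $(t-1)$-skeleton is built, its $\pi_{t-1}$ is the module of $(t-1)$-cycles of the universal cover, by the Hurewicz theorem. Schanuel's lemma bounds the number of generators of this module as stated, and we attach one $t$-cell for each generator.
\end{proof}

\begin{lem}\label{linear}
Fix $m$ and $j$. Every subgroup of $GL_m(\F_p)$, $p$ prime, has a subnormal series of bounded length with cyclic or simple factors. Each factor has a classifying space with one vertex and boundedly many cells in dimensions at most $j$. The bounds depend only on $m$ and $j$.
\end{lem}

\begin{proof}
By Larsen and Pink \cite{lp11}, such a group has a normal series whose four factors are a $p$-group, an abelian $p'$-group, a product of simple groups of Lie type in characteristic $p$, and a group of bounded order. The $p$-group has order at most $p^{m^2}$, and for the same reason there are at most $m^2$ simple factors. The abelian factor lifts to a diagonalizable group, so it has at most $m$ generators. This gives the series.

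Cyclic groups have classifying spaces with one cell in each dimension. Let $S$ be a non-abelian simple factor. Its Sylow subgroups are polycyclic of bounded length, by the first part. Hence $\dim H^i(S,M)/\dim M$ is bounded for $i\le j$ and all simple modules $M$ over finite fields. By a theorem of Swan \cite{sw65}, such a bound gives a free resolution of $\Z$ over $\Z S$ with bounded ranks in degrees at most $j$. By \cite{gkkl}, finite simple groups have presentations with boundedly many generators and relations, with the possible exception of the Ree groups ${}^2G_2$. Those can occur here only with bounded order. Now apply Lemma \ref{cells}(b).
\end{proof}

Below, $d(A)$ is the minimal number of generators of $A$.

\begin{prop}\label{finite}
Fix $j$ and $c$, and let $q\ge 2$ vary.
\begin{itemize}
\item[(a)] Every subgroup of $\Delta/G(q)$ has a classifying space with one vertex and $O(\lambda(q)^i)$ cells of dimension $i$, for $i\le j$.
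\item[(b)] The group $G(q)/G(q^c)$ is polycyclic of bounded length.
\item[(c)] If $A$ is a $\Delta/G(q)$-module, finitely generated as an abelian group, then $d(H_s(\Delta/G(q),A))=O(\omega(q)^{\lfloor s/2\rfloor}d(A))$ for $s\le j$.
\end{itemize}
\end{prop}

\begin{proof}
Write $q=\prod p^{e_p}$ and $Q_p=SL_n(\cO/p^{e_p}\cO)$. By (F1), $\Delta/G(q)$ is a central extension of $\prod Q_p$ by a cyclic group. Note that $SL_n(\cO,r)/SL_n(\cO,r')$ is abelian with at most $n^2d$ generators whenever $r\mid r'\mid r^2$. Together with (F1), this gives (b).

(a) The same remark shows that the kernel of $Q_p\to SL_n(\cO/p\cO)\subseteq GL_{nd}(\F_p)$ is polycyclic of length $O(\log(2e_p))$. Thus our subgroup has a subnormal series with $O(\sum_p\log(2e_p))$ factors as in Lemma \ref{linear}. The sum is at most twice the logarithm of the number of divisors of $q$, so it is $O(\lambda(q))$. Apply Lemma \ref{cells}(a) repeatedly.

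(c) Let $M$ be a finite dimensional module over an algebraically closed field of characteristic $\ell>0$. We first claim that $\dim H_s(Q_p,M)=O(\dim M)$, uniformly in $p$ and $e_p$. It suffices to bound $\dim H^s(P,\F_\ell)$ for a Sylow $\ell$-subgroup $P$ of $Q_p$. If $\ell\ne p$, then $P$ embeds in $GL_{nd}(\F_p)$ and Lemma \ref{linear} applies.

If $\ell=p$, let $K_i$ be the congruence subgroup of level $p^i$ in $SL_n(\cO\otimes\Z_p)$. We may assume that $e_p\geq2$. Then $K_2/K_{e_p}$ is normal in $P$, with polycyclic quotient of bounded length. The groups $K_2$ and $K_{e_p}$ are uniform of bounded dimension, so their mod $p$ cohomology rings are exterior algebras of bounded dimension \cite{la65}. The Hochschild--Serre spectral sequence now bounds $\dim H^s(K_2/K_{e_p},\F_p)$ by induction on $s$. This proves the claim.

Next let $M=\bigotimes M_p$ be a simple module for $\prod Q_p$. If $M_p$ is non-trivial, then $H_0(Q_p,M_p)=0$. If it is trivial, then $H_1(Q_p,M_p)=0$, since $Q_p$ is perfect. So a non-zero term of the K\"unneth formula in degree $s$ involves at most $s$ non-trivial $M_p$, and at most $\lfloor s/2\rfloor$ trivial ones in positive degree. Hence
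$$\dim H_s(\textstyle\prod Q_p,M)=O(\omega(q)^{\lfloor s/2\rfloor}\dim M).$$
This extends to all $M$ by composition series, and to $\Delta/G(q)$ by the spectral sequence of the central extension. Finally, $\dim (H_s(A)\otimes\F_\ell)\le\dim H_s(A/\ell A)+\dim H_{s-1}(A[\ell])$, and both $A/\ell A$ and $A[\ell]$ have dimension at most $d(A)$.
\end{proof}

\subsection{Reduction to Principal Congruence Subgroups}

The heart of the paper is the following statement.

\begin{thm}\label{reduced}
There is an integer $q_0=q_0(n,\cO)\ge2$ with the following property. If $n\ge4j+1$ and $q_0\mid q$, then $G(q)$ has a classifying space with one vertex and $O(\omega(q)^{i-1})$ cells of dimension $i$, for $1\le i\le j$.
\end{thm}

\begin{prop}
Theorem \ref{reduced} implies Theorems \ref{main} and \ref{principal}.
\end{prop}

\begin{proof}
The group $G(q_0q)$ is normal of bounded index in $SL_n(\cO,q)$. So Theorem \ref{principal} follows from Lemma \ref{cells}(a).

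Let $\Gamma$ have index $v$ in $\Delta$. It meets each of the groups $e_{ab}(\cO)$ in a subgroup of index at most $v$. Hence it contains $E(q_1)$ for some $q_1\le v^{n^2}$. By (F2) it contains $G(q)$, where $q=q_0q_1^2$. Both $\omega(q)$ and $\lambda(q)$ are $O(\lambda(v))$. Apply Lemma \ref{cells}(a) to $G(q)\trianglelefteq\Gamma$, using Proposition \ref{finite}(a) for the quotient.
\end{proof}

\section{Volodin Spaces}\label{sec:volodin}

From now on a \emph{level} is a positive multiple of $q_0$. The integer $q_0$ is fixed in Lemma \ref{connected}. The letters $I,J,N$ denote subsets of $\{1,\dots,n\}$.

\begin{defn}
A \emph{family} is a collection of abelian groups $A(q)$, indexed by the levels, with compatible transition maps $A(q')\to A(q)$ for $q\mid q'$. It is \emph{null} if there is $c$ such that $A(q^c)\to A(q)$ vanishes for all $q$. It belongs to the class $\cC_a$ if there is $c$ such that the image of $A(q^c)\to A(q)$ has $O(\omega(q)^a)$ generators, uniformly in $q$.
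\end{defn}

Since $\omega(q^c)=\omega(q)$, the null families and the classes $\cC_a$ are closed under sub-families, quotients and extensions. So we may argue modulo any of these classes. A morphism is \emph{pro-injective} if its kernel is null, \emph{pro-surjective} if its cokernel is null, and a \emph{pro-isomorphism} if both are.

For a total order $\sigma$ on $J$, let $T_\sigma(q)$ be the unitriangular group generated by the $e_{ab}(t)$ with $a<_\sigma b$ and $t\in q\cO$. The \emph{Volodin space} $V_J(q)$ is the simplicial set whose simplices are the tuples $(g_0,\dots,g_p)$ in $G_J(q)$ which lie in a single coset $gT_\sigma(q)$, for some $\sigma$. The group $G_J(q)$ acts freely on it by left multiplication, with quotient
$$X_J(q)=\bigcup_\sigma BT_\sigma(q)\subseteq BG_J(q).$$
Every intersection of the spaces $BT_\sigma(q)$ is the classifying space of a finitely generated torsion-free nilpotent group of Hirsch length at most $n^2d$. Replacing the union by a homotopy colimit, and each intersection by a complex with boundedly many cells, we see that
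\begin{equation}\label{Xsmall}
X_J(q)\ \text{is homotopy equivalent to a complex with $O(1)$ cells.}
\end{equation}

The components of $V_J(q)$ correspond to the cosets of $E_J(q)$ in $G_J(q)$. So (F2) says that the family $\widetilde H_0(V_J)$ is null. Homology has integer coefficients unless others are indicated.

\subsection{Three Homotopies}

All our homotopies come from one observation. Let $f,f'$ be maps from the vertices of a simplicial set to $G_N(q)$. Suppose that the images of each simplex under $f$ and under $f'$ lie together in one coset $gT_\sigma(q)$. Then $f$ and $f'$ define homotopic maps to $V_N(q)$. We call such maps \emph{contiguous}.

For $i\in N$, let $R_i(q)$ and $C_i(q)$ be the groups generated by the $e_{ib}(t)$ and by the $e_{bi}(t)$ respectively, with $b\in N\setminus i$ and $t\in q\cO$. They are normalized by $SL_{N\setminus i}(\cO)$. If $\sigma$ is an order on $N\setminus i$, then $R_i(q)T_\sigma(q)$ and $C_i(q)T_\sigma(q)$ are the groups attached to the orders obtained by putting $i$ first and last respectively.

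\begin{lem}\label{homotopies}
Let $|N|\ge4$, and let $i,a,b\in N$ with $a\neq b$.
\begin{itemize}
\item[(a)] The image of $H_*(V_{N\setminus i}(q))$ in $H_*(V_N(q))$ is fixed pointwise by $G_N(q^4)$.
\item[(b)] Let $x$ be an elementary matrix $e_{ib}(t)$ or $e_{bi}(t)$, with $b\neq i$ and $t\in q^{-4}\cO$. Then $g\mapsto xgx^{-1}$ defines a map $V_{N\setminus i}(q^5)\to V_N(q)$ which is homotopic to the inclusion.
\item[(c)] The image of $H_*(V_{N\setminus b}(q^{18}))$ in $H_*(V_N(q))$ is contained in the image of $H_*(V_{N\setminus a}(q))$.
\end{itemize}
\end{lem}

\begin{proof}
(a) Let $u$ lie in $R_i(q)$ or $C_i(q)$, and let $g\in G_{N\setminus i}(q)$. Then $ug=g\cdot g^{-1}ug$, and $g^{-1}ug$ lies in the same group as $u$. So $g\mapsto ug$ is contiguous to the inclusion, and $u$ fixes the image. The group generated by $R_i(q)$ and $C_i(q)$ contains $E_N(q^2)$, and hence $G_N(q^4)$.

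(b) We have $xgx^{-1}=g\cdot(g^{-1}xgx^{-1})$. Since $g\equiv1 \bmod q^5$, the second factor lies in $R_i(q)$ or $C_i(q)$, according to the shape of $x$. So the map is contiguous to the inclusion.

(c) Put $r=q^4$, $x_1=e_{ba}(r^{-1})$, $h=e_{ab}(-r)$ and $x_2=e_{ba}(-r^{-1})$. Then
$$hx_1=x_2w,\qquad\text{where } w=\begin{pmatrix}0&-r\\ r^{-1}&0\end{pmatrix}\text{ in the block }\{a,b\}.$$
Write $\kappa_x$ for conjugation by $x$, and $\iota:V_{N\setminus b}(q^{18})\to V_N(q)$ for the inclusion. By (b), $\kappa_{x_1}\simeq\iota$.

Let $\sigma$ be an order on $N\setminus b$, and let $\sigma'$ be obtained by inserting $b$ immediately after $a$. Checking on generators, $\kappa_{x_1}(T_\sigma(q^{18}))\subseteq T_{\sigma'}(q)$. Also $h\in T_{\sigma'}(q)$. So $g\mapsto\kappa_{x_1}(g)h^{-1}$ is contiguous to $\kappa_{x_1}$. Multiplying on the left by $h$ gives $\kappa_{hx_1}\simeq h\cdot\iota$.

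By (F2), $G_{N\setminus b}(q^{18})\subseteq E_{N\setminus b}(q^9)$. It follows that $\kappa_w$ maps $V_{N\setminus b}(q^{18})$ into $V_{N\setminus a}(q^5)$. By (b) with $i=a$, we have $\kappa_{hx_1}=\kappa_{x_2}\kappa_w\simeq\kappa_w$. Thus $\iota_*=h^{-1}\cdot(\kappa_w)_*$ on homology. By (a), this equals $(\kappa_w)_*$.
\end{proof}

\subsection{A Covering and Its Nerve}

Fix $N$ and write $V=V_N(q)$. For a pair $x=(i,u)$, with $i\in N$ and $u\in G_N(q)\eps_i$, let $V[x]\subseteq V$ consist of the simplices all of whose vertices satisfy $g\eps_i=u$. These subspaces cover $V$, because $T_\sigma(q)$ fixes $\eps_i$ when $i$ is the first element of $\sigma$. Let $\cN=\cN(q)$ be the nerve of this covering. We call $i$ the \emph{colour} of the vertex $(i,u)$, and write $V[s]=\bigcap_{x\in s}V[x]$ for a simplex $s$.

Every simplex of $\cN$ is a $G_N(q)$-translate of exactly one of the simplices $s_I=\{(i,\eps_i):i\in I\}$. Repeated use of (F3) identifies the simplices when $|I|\le|N|-2$. Namely, $\{(i,u_i):i\in I\}$ is a simplex if and only if $u_i\equiv\eps_i \bmod q$ for all $i$, and the $u_i$ are linearly independent modulo every prime of $\cO$.

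Suppose that $J=N\setminus I$ has at least three elements. By (F1), the stabilizer of $s_I$ is $P_I(q)=U_I(q)\rtimes G_J(q)$, where $U_I(q)$ is generated by the $e_{ib}(t)$ with $i\in I$, $b\in J$ and $t\in q\cO$. Let $\pi:P_I(q)\to G_J(q)$ be the projection. For each order $\tau$ on $J$, the group $U_I(q)T_\tau(q)$ lies in some $T_\sigma(q)$: put $I$ first. Hence a tuple in $P_I(q)$ is a simplex of $V$ exactly when its image under $\pi$ is a simplex of $V_J(q)$. Moreover, $\pi$ is contiguous to the identity. So
\begin{equation}\label{retract}
V_J(q)\hookrightarrow V[s_I]\ \text{ is a homotopy equivalence, with inverse }\pi .
\end{equation}

\begin{lem}\label{connected}
One can choose $q_0$ so that $\cN(q)$ is $m$-connected for all levels $q$, whenever $m\ge1$ and $|N|\ge2m+3$.
\end{lem}

\begin{proof}
To each simplex $s$ of dimension at most $m$, including the empty one, we attach a finite cone $\Phi(s)\subseteq\cN$, by induction on $|s|$. Its base is the union $Y$ of $s$ and of all $\Phi(t)$ with $t\subsetneq s$. If $I$ is the set of colours of $s$, its apex is a vertex whose colour $c$ is the $(|s|+1)$-th smallest element of $N\setminus I$. This element exists because $|N|\ge 2|s|+1$.

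By induction, $Y$ uses only colours from $I$ and from the $|s|$ smallest elements of $N\setminus I$. So it does not use $c$. Each simplex of $Y$ has at most $|s|\le|N|-2$ vertices, and the number of simplices of $Y$ is at most some $B=B(n)$.

We need a vector $u\in\eps_c+q\cO^N$ which is independent of each simplex of $Y$ modulo every prime $\mathfrak p$. For $\mathfrak p\mid q$ this is automatic. Each simplex of $Y$ spans a direct summand $W$ of $\cO^N$ of corank at least two. By the usual count of primitive vectors, the $u$ which lie in $W+\mathfrak p\cO^N$ for some $\mathfrak p\nmid q$ have upper density at most $\sum_{\mathfrak p\nmid q}|\cO/\mathfrak p|^{-2}$ in $\eps_c+q\cO^N$. Choose $q_0\geq 2$ with
$$B\sum_{\mathfrak p\nmid q_0}|\cO/\mathfrak p|^{-2}<1 .$$
Then $u$ exists. The simplices of the resulting cone have at most $m+2\le|N|-2$ vertices, so they belong to $\cN$.

The complexes $\Phi(s)$ are contractible and increase with $s$. They carry both the inclusion of the $m$-skeleton and the constant map to the point $\Phi(\emptyset)$. Hence this inclusion is null-homotopic.
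\end{proof}

\subsection{Stability}

\begin{prop}\label{stability}
Let $j\geq0$.
\begin{itemize}
\item[(a)] If $j\ge1$ and $|N|\ge4j+2$, then $H_j(V_{N\setminus i})\to H_j(V_N)$ is pro-surjective for every $i\in N$. Consequently, for all large $c$, the group $G_N(q^c)$ acts trivially on the image of $H_j(V_N(q^c))$ in $H_j(V_N(q))$.
\item[(b)] If $J\subseteq N$ and $|J|\ge4j+3$, then $H_j(V_J)\to H_j(V_N)$ is a pro-isomorphism.
\end{itemize}
\end{prop}

\begin{proof}
The second sentence of (a) follows from the first by Lemma \ref{homotopies}(a). For $j=0$, part (b) follows from (F2). Let $j\ge1$, and assume (b) in all degrees $r<j$.

The covering gives a spectral sequence of families
$$E^1_{p,r}=\bigoplus_{\dim s=p}H_r(V[s])\ \Longrightarrow\ H_{p+r}(V).$$
The inclusions $V[s]\subseteq V$ define a chain map from $E^1_{\bullet,r}$ to the chain complex of $\cN$ with constant coefficients $H_r(V)$. On the summand of $s=gs_I$, this map is the translate by $g$ of $H_r(V_{N\setminus I})\to H_r(V_N)$, by \eqref{retract}. Translation commutes with the transition maps. So, for $r<j$, the chain map is a pro-isomorphism in every degree $p$ with $|N|-p-1\ge4r+3$. With Lemma \ref{connected} we conclude that
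\begin{equation}\label{vanish}
E^2_{p,r}\ \text{is null if }\ r<j,\ \ p\ge1,\ \ |N|\ge p+4r+5\ \text{ and }\ |N|\ge2p+3.
\end{equation}

(a) When $|N|\ge4j+2$, \eqref{vanish} covers all terms with $p+r=j$ and $p\geq 1$. So $\bigoplus_xH_j(V[x])\to H_j(V)$ is pro-surjective. For a suitable $c$, the image of $H_j(V(q^c))$ in $H_j(V(q))$ therefore lies in the sum of the $G_N(q^{18})$-translates of the images of the groups $H_j(V_{N\setminus b}(q^{18}))$, $b\in N$. By Lemma \ref{homotopies}(a) the translations have no effect. By Lemma \ref{homotopies}(c) all these images lie in the image of $H_j(V_{N\setminus i}(q))$.

(b) It suffices to treat $J=N\setminus 1$, say, with $|N|\ge4j+4$, and only injectivity remains. Now \eqref{vanish} covers all terms with $p+r=j+1$ and $p\ge2$. So $E^2_{0,j}\to H_j(V)$ is pro-injective. We will construct, for large $c$, a map
$$\psi:E^2_{0,j}(q^c)\to H_j(V_{N\setminus1}(q))$$
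whose composition with $H_j(V_{N\setminus1}(q^c))\to E^2_{0,j}(q^c)$ is the transition map. This will finish the proof.

Let $\theta_i:V_{N\setminus i}\to V_{N\setminus1}$ be the isomorphism given by interchanging the indices $1$ and $i$, with $\theta_1$ the identity. Given a vertex $x=gs_{\{i\}}$ of $\cN(q^c)$, define $\psi$ on $H_j(V[x])$ by applying $g^{-1}$, then $\pi$, then $\theta_i$, and then the transition map. Another choice of $g$ changes this by the action of an element of $G_{N\setminus i}(q^c)$. By (a) for $N\setminus i$, the result is the same when $c$ is large.

It remains to check that the two ends of an edge $gs_{\{i,i'\}}$ give the same map on its homology. We may use the same $g$ for both ends. By \eqref{retract}, we then have to compare $\theta_i$ and $\theta_{i'}$ on $H_j(V_{N\setminus\{i,i'\}})$. If $1\in\{i,i'\}$, both are induced by the inclusion. Otherwise they agree on $V_{N\setminus\{1,i,i'\}}$. By (a) for $N\setminus\{i,i'\}$, they then agree after the transition map, for large $c$.
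\end{proof}

\section{Proof of the Upper Bound}\label{sec:upper}

We write $\omega=\omega(q)$. The algebraic part of Theorem \ref{reduced} is proved together with a bound for the homology of the Volodin spaces.

\begin{prop}\label{induction}
Let $j\ge1$ and $|N|\ge4j+1$.
\begin{itemize}
\item[(a)] The family $H_{j-1}(V_N)$ belongs to $\cC_{j-1}$.
\item[(b)] For every level $q$, the module $\Z$ has a free resolution over $\Z G_N(q)$ of rank $1$ in degree $0$ and of rank $O(\omega^{i-1})$ in degree $i$, for $1\le i\le j$.
\end{itemize}
\end{prop}

For $j=1$, part (a) follows from (F2). For (b), note that $G_N(q^2)\subseteq E_N(q)\subseteq G_N(q)$, and that $E_N(q)$ and $G_N(q)/G_N(q^2)$ have $O(1)$ generators. Hence so does $G_N(q)$. In the next two subsections we let $j\ge2$ and assume the proposition for all smaller values of $j$. Note that the results of Section \ref{sec:cong} apply to the block $SL_N$.

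\subsection{The Homology of the Volodin Space}

Let $J$ be either $N$ or a set $N\setminus\{a,b\}$. Then $|J|\ge4j-1$, so the inductive hypothesis applies to $J$. Consider the spectral sequence of families
$$E^2_{p,r}=H_p(G_J,H_r(V_J))\ \Longrightarrow\ H_{p+r}(X_J),$$
modulo the class $\cC_{j-1}$. Its limit vanishes, by \eqref{Xsmall}.

Let $1\le p\le j-1$ and $1\le r\le j-2$. For large $c$, the transition map of $E^2_{p,r}$ factors through $H_p(G_J(q^c),A)$, where $A$ is the image of $H_r(V_J(q^c))$ in $H_r(V_J(q))$. By induction, $A$ has $O(\omega^r)$ generators, and $G_J(q^c)$ has a resolution of rank $O(\omega^{p-1})$ in degree $p$. Thus $E^2_{p,r}\in\cC_{p+r-1}$, and this term vanishes when $p+r\le j$.

By (F2), $E^2_{j,0}$ is pro-isomorphic to $H_j(G_J)$. By Proposition \ref{stability}(a), $E^2_{0,j-1}$ is pro-isomorphic to $H_{j-1}(V_J)$. Therefore the differential $d^j$ gives an isomorphism
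\begin{equation}\label{transgression}
H_j(G_J)\cong H_{j-1}(V_J)\qquad\text{modulo }\cC_{j-1},
\end{equation}
which is natural in $J$. By Proposition \ref{stability}(b), it follows that the cokernel of $H_j(G_{N\setminus\{a,b\}})\to H_j(G_N)$ belongs to $\cC_{j-1}$.

The group $\Delta_N=SL_N(\cO)$ acts on the family $H=H_j(G_N)$ by conjugation. An elementary matrix $e=e_{ab}(t)$ centralizes $G_{N\setminus\{a,b\}}$. So $e-1$ factors through the above cokernel, and $(e-1)H\in\cC_{j-1}$. Finitely many such matrices generate $\Delta_N$, and the sum of the corresponding families $(e-1)H$ is the kernel of the map from $H$ to its coinvariants $H_{\Delta_N}$. So this kernel belongs to $\cC_{j-1}$.

To bound the coinvariants we use the Hochschild--Serre spectral sequence of $G_N(q)\trianglelefteq\Delta_N$. It gives
$$d(H(q)_{\Delta_N})\le d(H_j(\Delta_N))+\sum_{s=2}^{j+1}d\Big(H_s\big(\Delta_N/G_N(q),\,H_{j+1-s}(G_N(q))\big)\Big).$$
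The first term is a finite constant \cite{bs73}. For $2\le s\le j$, the inductive hypothesis and Proposition \ref{finite}(c) bound the $s$-th term by $O(\omega^{\lfloor s/2\rfloor+j-s})$. The term $s=j+1$ is $O(\omega^{\lfloor(j+1)/2\rfloor})$. Since $j\ge2$, all the exponents are at most $j-1$. Hence $H\in\cC_{j-1}$, and \eqref{transgression} proves part (a).

\subsection{Free Resolutions}

Fix a level $q$, and write $G_c=G_N(q^c)$ and $G=G_1$. Let $M$ be any $G$-module, and let $A$ be a complex of $G_c$-modules. We call a class in $\Ext^j_{G_c}(A,M)$ \emph{negligible} if it vanishes after $M$ is divided by a $G$-submodule with $O(\omega^{j-1})$ generators. The implied constant must not depend on $q$, on $M$ or on the class. If $A$ is quasi-isomorphic to a bounded below free complex of rank $O(\omega^{j-1})$ in degree $j$, then every class is negligible: divide by the values of a cocycle on a basis.

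It suffices to prove that every $\xi\in H^j(G,M)$ is negligible. Indeed, let $F_\bullet$ be the resolution given by induction, and let $\Omega\subseteq F_{j-1}$ be the module of cycles. Take $M=\Omega$, and let $\xi$ be the class of the identity map. If $\xi$ vanishes in $\Omega/M'$, then the quotient map $\Omega\to\Omega/M'$ extends to $F_{j-1}$. So $\Omega$ needs at most $d(M')+\operatorname{rank}F_{j-1}=O(\omega^{j-1})$ generators, and we can continue the resolution.

We will divide $M$ a bounded number of times, keeping the same letter for the quotient.

\medskip
\emph{Step 1: we may assume that $\xi$ restricts to zero on $G_c$, for some bounded $c$.}

Let $D_c$ be the cone of the augmentation $C_*(V_N(q^c))\to\Z$. It is a complex of $G_c$-modules with $H_t(D_c)=\widetilde H_{t-1}(V_N(q^c))$. We denote by $\tau_{\le t}D_c$ its truncation with the same homology in degrees at most $t$ and none above.

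The pull-back of $\xi$ to $C_*(V_N(q))$ is a class in $H^j(X_N(q);M)$, which is negligible by \eqref{Xsmall}. After dividing $M$, the class $\xi$ therefore comes from
$$\Ext^j_G(D_1,M)=\Ext^j_G(\tau_{\le j}D_1,M).$$

Suppose that $\xi|_{G_c}$ comes from a class $\eta\in\Ext^j_{G_c}(\tau_{\le t}D_c,M)$, where $1\le t\le j$. Consider the triangle
$$H_t(D_c)[t]\to\tau_{\le t}D_c\to\tau_{\le t-1}D_c,$$
and let $\eta'$ be the restriction of $\eta$ to its first term. Choose a large multiple $c'$ of $c$, and let $A$ be the image of $H_t(D_{c'})$ in $H_t(D_c)$. If $t=1$, then $A=0$. If $t\ge2$, then $A$ is an abelian group with $O(\omega^{t-1})$ generators, by part (a) and the inductive hypothesis. Moreover, $G_{c'}$ acts trivially on it, by Proposition \ref{stability}(a).

Tensor a two-term free resolution of the abelian group $A$ with the resolution of $G_{c'}$ given by induction. This resolves $A[t]$, with rank $O(\omega^{t-1}\omega^{j-t})=O(\omega^{j-1})$ in degree $j$. The pull-back of $\eta'$ to level $q^{c'}$ factors through $A[t]$, so it is negligible. After dividing $M$ again, $\xi|_{G_{c'}}$ comes from $\tau_{\le t-1}D_{c'}$.

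We descend in this way from $t=j$ to $t=0$. Since $\tau_{\le0}D_c$ is acyclic, this completes Step 1.

\medskip
\emph{Step 2: a class which restricts to zero on $G_c$ is negligible.}

By Proposition \ref{finite}(b), $\Z$ has a free resolution $P_\bullet$ over $\Z[G/G_c]$ with $P_0=\Z[G/G_c]$ and with $O(1)$ rank in each degree at most $j$. Regard it as a complex of $G$-modules. By Shapiro's lemma, the pull-back of $\xi$ to $P_0$ is $\xi|_{G_c}=0$. So $\xi$ comes from the quotient complex $P_{\ge1}$.

Each copy of $\Z[G/G_c]$ is resolved by inducing the resolution of $G_c$ to $G$. These resolutions assemble into a free complex quasi-isomorphic to $P_{\ge1}$, as in \cite{wa61}. Its degree $j$ part involves only the degrees $0,\dots,j-1$ of the resolution of $G_c$. So it has rank $O(\omega^{j-2})$, and $\xi$ is negligible.

\medskip
This completes the proof of Proposition \ref{induction}. \qed

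\subsection{Relations}

A small resolution does not by itself give a small presentation, so dimension two needs a separate argument. Here $N=\{1,\dots,n\}$.

\begin{prop}\label{relations}
If $n\ge9$, then for every level $q$ the group $G(q)$ has a presentation with $O(1)$ generators and $O(\omega)$ relations.
\end{prop}

\begin{proof}
Let $\St_J(q)=\pi_1(X_J(q))$. It is generated by the groups $T_\sigma(q)$, subject to the relations which hold in each of them. By \eqref{Xsmall} it has a presentation with $O(1)$ generators and relations. It maps onto $E_J(q)$, with kernel $K_J(q)=\pi_1(V_J(q),1)$. We use the same names for elementary matrices, and for the groups $R_i(q)$ and $C_i(q)$, and for their copies in $\St(q)$. The image of $\St_{N\setminus i}(q)$ normalizes $R_i(q)$ and $C_i(q)$, and acts on them through $E_{N\setminus i}(q)$.

We claim that the image of $K(q^2)$ in $K(q)$ is abelian. Let $L$ be the normal closure in $\St(q)$ of the images of all the groups $K_{N\setminus i}(q)$. The subgroup generated by $R_i(q)$ and $C_i(q)$ is normal in $\St(q)$, is centralized by $K_{N\setminus i}(q)$, and contains the image of $\St(q^2)$. So $L$ centralizes the image of $\St(q^2)$. It suffices to show that $K(q^2)$ maps into $L$.

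The complex $\cN(q^2)$ is simply connected, and the simplex $s_N$ is a strict fundamental domain for $G(q^2)$. Hence $G(q^2)$ is the amalgam of the groups $P_{\{i\}}(q^2)$ along the groups $P_{\{i,i'\}}(q^2)$ \cite{br84}. In $\St(q)/L$, the subgroup generated by $R_i(q)$ and $\St_{N\setminus i}(q)$ maps isomorphically onto $R_i(q)\rtimes E_{N\setminus i}(q)$. By (F2), the latter group contains $P_{\{i\}}(q^2)$. We obtain lifts $P_{\{i\}}(q^2)\to\St(q)/L$.

By (F2) again, every element of $P_{\{i,i'\}}(q^2)$ is a product of matrices $e_{ab}(t)$ with $t\in q\cO$ and $b\notin\{i,i'\}$. So the lifts for $i$ and $i'$ agree on it. They therefore define a homomorphism $G(q^2)\to\St(q)/L$, through which the natural map from $\St(q^2)$ factors. This proves the claim.

The abelianization of $K(q^2)$ is a direct summand of $H_1(V(q^2))$, and $H_1(V)\in\cC_1$ by Proposition \ref{induction}(a). So there is a constant $c$ for which the image of $K(q^c)$ in $K(q)$ has $O(\omega)$ generators. Let $F$ be the quotient of $\St(q)$ by their normal closure. It has $O(1)$ generators and $O(\omega)$ relations. Put $H=G(q^{2c})$. Since $H\subseteq E(q^c)$, the inclusion of $H$ in $G(q)$ factors as
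$$H\longrightarrow F\longrightarrow G(q).$$

The group $H$ has $O(1)$ generators. The quotient $G(q)/H$ has $O(1)$ generators and relations, by Proposition \ref{finite}(b). So $G(q)$ is presented on $O(1)$ generators by $O(1)$ relations together with all the relations of $H$. Add the generators and relations of $F$. Add also the $O(1)$ relations which express the generators of $H$ through those of $F$, and the generators of $F$ through those of $G(q)$. All of these hold in $G(q)$, and they imply the relations of $H$, which we may now discard.
\end{proof}

Propositions \ref{induction}(b) and \ref{relations}, together with Lemma \ref{cells}(b), give Theorem \ref{reduced}. (For $j=1$ only the bound on the number of generators is needed.) Theorems \ref{main} and \ref{principal} follow. \qed

\section{Between the Upper and the Lower Bound}

The subgroups which show that our estimate is sharp are of the kind used in \cite[Section 4]{ls22} for the number of generators. In higher degrees one has to show that the cohomology of a finite quotient survives in the lattice. For this we use Theorem \ref{principal}.

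\begin{proof}[Proof of Theorem \ref{lower}]
Let $q$ be the product of the odd primes up to $x$, and let $\omega=\omega(q)$. Choosing $\operatorname{diag}(-1,-1,1,\dots,1)$ or the identity modulo each of these primes, we get a subgroup $A\cong\F_2^{\,\omega}$ of $SL_n(\cO/q\cO)$. Let $\Gamma$ be its pre-image in $\Delta$. Its index $v$ tends to infinity with $x$ and is at most $q^{n^2d}$. So $\lambda(v)=O(\omega)$, by the prime number theorem.

Consider the Hochschild--Serre spectral sequence of $SL_n(\cO,q)\trianglelefteq\Gamma$ with coefficients in $\F_2$. The term $E_2^{j,0}=H^j(A,\F_2)$ has dimension $\binom{\omega+j-1}{j}\ge\omega^j/j!$. It receives differentials from the terms
$$H^{j-t-1}\big(A,H^t(SL_n(\cO,q),\F_2)\big),\qquad 1\le t\le j-1 .$$
By Theorem \ref{principal}, each of them has dimension $O(\omega^{j-t-1}\omega^{t-1})=O(\omega^{j-2})$. Hence $\dim H^j(\Gamma,\F_2)\ge\omega^j/j!-O(\omega^{j-2})$.
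\end{proof}

We close with what has not been proved. Some restriction on $j$ is necessary, since the top Betti number of $SL_n(\Z,p)$ grows at least like a power of $p$ \cite{lsz76}. We have no reason to think that $n\ge4j+1$ is the right restriction, and the range $j\le n-2$ of \cite{abfg} is a natural target. Unlike those of \cite{ls22}, our constants depend on the commensurability class. We have also treated only $SL_n$. For other non-uniform lattices of large rational rank, a first step would be an analogue of Lemma \ref{connected}. For uniform lattices there are no unipotent subgroups from which to build $X(q)$, and our method says nothing about them.

\begin{thebibliography}{99}

\bibitem{abfg} M. Abert, N. Bergeron, M. Fr\k{a}czyk and D. Gaboriau, \emph{On homology torsion growth}, arXiv:2106.13051.

\bibitem{agn17} M. Abert, T. Gelander and N. Nikolov, \emph{Rank, combinatorial cost, and homology torsion growth in higher rank lattices}, Duke Math. J. 166 (2017).

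\bibitem{bass} H. Bass, \emph{Algebraic K-theory}, Benjamin, 1968.

\bibitem{bms} H. Bass, J. Milnor and J.-P. Serre, \emph{Solution of the congruence subgroup problem for $SL_n$ $(n\ge3)$ and $Sp_{2n}$ $(n\ge2)$}, Publ. Math. IH\'ES 33 (1967).

\bibitem{bs73} A. Borel and J.-P. Serre, \emph{Corners and arithmetic groups}, Comment. Math. Helv. 48 (1973).

\bibitem{br84} K. S. Brown, \emph{Presentations for groups acting on simply-connected complexes}, J. Pure Appl. Algebra 32 (1984).

\bibitem{ca15} F. Calegari, \emph{The stable homology of congruence subgroups}, Geom. Topol. 19 (2015).

\bibitem{ce16} F. Calegari and M. Emerton, \emph{Homological stability for completed homology}, Math. Ann. 364 (2016).

\bibitem{ch84} R. Charney, \emph{On the problem of homology stability for congruence subgroups}, Comm. Algebra 12 (1984).

\bibitem{fmw} M. Fr\k{a}czyk, S. Mellick and A. Wilkens, \emph{Poisson--Voronoi tessellations and fixed price in higher rank}, arXiv:2307.01194.

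\bibitem{gh06} T. Geisser and L. Hesselholt, \emph{Bi-relative algebraic K-theory and topological cyclic homology}, Invent. Math. 166 (2006).

\bibitem{geo} R. Geoghegan, \emph{Topological Methods in Group Theory}, Springer, 2008.

\bibitem{gkkl} R. Guralnick, W. Kantor, M. Kassabov and A. Lubotzky, \emph{Presentations of finite simple groups: a quantitative approach}, J. Amer. Math. Soc. 21 (2008).

\bibitem{vdk80} W. van der Kallen, \emph{Homology stability for linear groups}, Invent. Math. 60 (1980).

\bibitem{lp11} M. Larsen and R. Pink, \emph{Finite subgroups of algebraic groups}, J. Amer. Math. Soc. 24 (2011).

\bibitem{la65} M. Lazard, \emph{Groupes analytiques $p$-adiques}, Publ. Math. IH\'ES 26 (1965).

\bibitem{lsz76} R. Lee and R. H. Szczarba, \emph{On the homology and cohomology of congruence subgroups}, Invent. Math. 33 (1976).

\bibitem{ls22} A. Lubotzky and R. Slutsky, \emph{On the asymptotic number of generators of high rank arithmetic lattices}, Michigan Math. J. 72 (2022).

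\bibitem{pu15} A. Putman, \emph{Stability in the homology of congruence subgroups}, Invent. Math. 202 (2015).

\bibitem{sv05} R. Sharma and T. N. Venkataramana, \emph{Generations for arithmetic groups}, Geom. Dedicata 114 (2005).

\bibitem{sl26} R. Slutsky, \emph{Sparse random covers and growth of torsion in first homology}, arXiv:2608.05037.

\bibitem{su82} A. Suslin, \emph{Stability in algebraic K-theory}, in Algebraic K-theory, Lecture Notes in Math. 966, Springer, 1982.

\bibitem{sw92} A. Suslin and M. Wodzicki, \emph{Excision in algebraic K-theory}, Ann. of Math. 136 (1992).

\bibitem{sw65} R. Swan, \emph{Minimal resolutions for finite groups}, Topology 4 (1965).

\bibitem{ti76} J. Tits, \emph{Syst\`emes g\'en\'erateurs de groupes de congruence}, C. R. Acad. Sci. Paris 283 (1976).

\bibitem{vo71} I. Volodin, \emph{Algebraic K-theory as an extraordinary homology theory on the category of associative rings with a unit}, Izv. Akad. Nauk SSSR Ser. Mat. 35 (1971).

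\bibitem{wa61} C. T. C. Wall, \emph{Resolutions for extensions of groups}, Proc. Cambridge Philos. Soc. 57 (1961).

\end{thebibliography}

\end{document}
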